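\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[scale=0.8]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{NN}[thm]{}
\numberwithin{equation}{section}

\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\Ad}{\mathrm{Ad}\,}
\newcommand{\her}{\mathrm{her}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Det}{\mathrm{Det}}
\newcommand{\uK}{\underline{K}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bA}{\mathbb A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\ep}{\epsilon}
\newcommand{\wh}{\widehat}

\begin{document}

\title{Homomorphisms into pure $C^*$-algebras}
\author{Claude}
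\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a unital separable amenable $C^*$-algebra satisfying the Universal Coefficient Theorem, and let $B$ be a unital pure $C^*$-algebra whose quasitraces are traces. The algebra $B$ need not be simple, amenable, $\mathcal Z$-stable or finite, and its tracial simplex is arbitrary. We prove that two unital full monomorphisms $\phi,\psi:A\to B$ are approximately unitarily equivalent if and only if
$$[\phi]=[\psi]\ \text{in}\ KL(A,B),\qquad \phi_\sharp=\psi_\sharp\quad\text{and}\quad\phi^\ddag=\psi^\ddag ,$$
where the last two maps are those induced on $\Aff(\T(A))$ and on $U_\infty(A)/CU_\infty(A)$. We also determine the range of this invariant.
\end{abstract}

\maketitle

\section{Introduction}

A unital homomorphism from $C(X)$ into a matrix algebra is given, up to unitary equivalence, by a list of points of $X$, and so it is determined by its trace. For infinite dimensional targets the natural relation is approximate unitary equivalence, and traces no longer suffice. If $\phi,\psi:A\to B$ are approximately unitarily equivalent unital homomorphisms, then
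\begin{equation}\label{inv}
[\phi]=[\psi]\ \text{in}\ KL(A,B),\qquad \phi_\sharp=\psi_\sharp\quad\text{and}\quad\phi^\ddag=\psi^\ddag
\end{equation}
(see Section 2 for the notation). A uniqueness theorem asserts the converse.

Lin and Niu \cite{LN} proved the converse for unital separable simple amenable $\mathcal Z$-stable algebras $A$ and $B$ which satisfy the Universal Coefficient Theorem (UCT) and have rational tracial rank at most one. They also allowed certain non-simple $A$, and obtained partial results on the range of the invariant. Related results were found independently by Matui \cite{Mat}. The restriction on the tracial rank was removed by Gong, Lin and Niu \cite{GLN}. Carri\'on, Gabe, Schafhauser, Tikuisis and White \cite{CGSTW} classified the unital embeddings of every unital separable amenable $A$ satisfying the UCT into every unital separable simple amenable $\mathcal Z$-stable $B$, and announced a sequel allowing more general domains and targets. A version for stable algebras is given in \cite{GM}. The purely infinite case goes back to Kirchberg and Phillips; see \cite{Ga2,BG}.

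More recently, $\mathcal Z$-stability of the target has been removed in situations governed by a single trace. Hua and White \cite{HW} proved uniqueness for nuclear maps into II$_1$ factors and ultraproducts of finite factors. Elliott, Li and Niu \cite{ELN} proved existence and uniqueness when $B$ is separable, simple, exact, infinite dimensional and monotracial, with strict comparison and stable rank one; see also \cite{CHS}.

In this paper we remove simplicity, amenability and $\mathcal Z$-stability of $B$ at the same time, with no restriction on its traces. Denote by $\cP$ the class of unital pure $C^*$-algebras whose quasitraces are traces. Pureness is a condition on the Cuntz semigroup alone. A homomorphism is \emph{full} if it sends each nonzero element to an element lying in no proper closed ideal. This is automatic for a unital monomorphism if either algebra is simple. Let $A$ be unital, separable and amenable and satisfy the UCT, and let $B\in\cP$. We prove the following.

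\smallskip
\noindent\textbf{Uniqueness} (Theorem \ref{main}). \emph{Two unital full homomorphisms $A\to B$ are approximately unitarily equivalent if and only if \eqref{inv} holds.}

\smallskip
\noindent\textbf{Existence} (Theorem \ref{range}). \emph{Every unital $\kappa\in KL(A,B)$, together with any compatible faithful map $\lambda$ on traces, is induced by a unital full homomorphism. The approximate unitary equivalence classes of those inducing $(\kappa,\lambda)$ form a torsor under}
$$\Hom\big(K_1(A)/\Tor(K_1(A)),\ \Aff(\T(B))/\overline{\rho_B(K_0(B))}\big).$$

The class $\cP$ contains the targets of \cite[Theorem B]{CGSTW} and of the embedding theorem of \cite{ELN}. It contains every unital exact $\mathcal Z$-stable algebra \cite{Ro,Ha2}, whatever its ideal structure, including those which have both finite and purely infinite quotients. By \cite{AGKP,SV} it also contains $C(X)\otimes C^*_r(\mathbb F_2)$, which is neither simple, amenable, $\mathcal Z$-stable nor monotracial when $X$ is a compact metric space with more than one point. We retain the UCT and amenability of $A$; the exact non-amenable domains of \cite{Ga2,HW} are not treated.

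We follow the trace-kernel strategy of Schafhauser \cite{Sch} and of \cite{CGSTW}. Two of its ingredients are not available for $B\in\cP$.

The first is the classification of maps into the tracial quotient, which \cite{CETW} derives from complemented partitions of unity. In Section 3 we derive it from pureness, by a deterministic form of Haagerup's method \cite{Ha1} for assembling a unitary intertwiner in small steps. That comparison and divisibility can replace central sequences at the tracial level is the insight behind the recent solutions of the Toms--Winter conjecture \cite{EHSSTW,OAI}. Section 3 overlaps with these works, and we claim no priority for its structural results on the quotient. Complete proofs are included because we need them for non-simple $B$.

The second is the separable stability of the trace-kernel ideal, which fails as soon as $B$ has a nonzero traceless quotient. Our replacement, in Sections 4 and 5, is to make the two maps agree on one copy of an absorbing representation which has trace zero but is seen by every traceless quotient. The part on which they agree is then full, and has room for all the copies that stable uniqueness requires. The copies are produced by excision, as in \cite{EK,MS}. This argument treats finite and infinite targets together. Section 6 uses the same construction to prove existence.

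\section{Preliminaries}

\begin{NN}
For a unital $C^*$-algebra $B$, let $\T(B)$ be its tracial state space, which may be empty, and let $\Aff(\T(B))$ be the space of real continuous affine functions on it. We set $\Aff(\emptyset)=0$. Traces are extended to matrices without normalization. We write $\wh b(\tau)=\tau(b)$, $d_\tau(b)=\lim_n\tau(b^{1/n})$ and $\her(b)=\overline{bBb}$. The pairing is denoted $\rho_B:K_0(B)\to\Aff(\T(B))$. A unital homomorphism $\phi$ induces the map $\phi_\sharp(\wh a)=\wh{\phi(a)}$.

We call a positive map \emph{full} if it sends nonzero positive elements to full elements. We abbreviate ``completely positive contractive'' to c.p.c. Throughout, $A$ is a unital separable amenable $C^*$-algebra. The UCT is assumed only where stated.
\end{NN}

\begin{defn}\label{pure}
A $C^*$-algebra $B$ is \emph{pure} \cite{Wi} if its Cuntz semigroup has two properties. First, $(m+1)x\le my$ implies $x\le y$. Second, whenever $x'\ll x$ and $m\ge1$, there is $y$ with $my\le x$ and $x'\le(m+1)y$. Let $\cP$ be the class of unital pure $C^*$-algebras all of whose normalized $2$-quasitraces are traces.

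From now on $B\in\cP$. The class $\cP$ is closed under passing to matrix algebras, and we apply results about $B$ to $M_N(B)$ without comment. By \cite[Propositions 4.2 and 6.2]{ERS}:

\smallskip
(C) If $a\in(B\otimes\cK)_+$, if $b\in M_N(B)_+$ is full, and if $d_\tau(a)<d_\tau(b)$ for all $\tau\in\T(B)$, then $a\precsim b$.
\smallskip

This includes the case $\T(B)=\emptyset$. Recall that if $a\precsim b$ and $g\ge0$ is continuous and vanishes near $0$, then $g(a)=z^*z$ for some $z$ with $zz^*\in\her(b)$. Choose $y=[a]$ with $my\le[1]\le(m+1)y$. Then $[1]\le(m+1)[(a-\ep)_+]$ for some $\ep>0$. Taking $0\le g\le1$ equal to $1$ on $[\ep,\infty)$ and $b=1$, we obtain:

\smallskip
(D) For each $m$ there is a positive contraction $k\in B$ such that $(k-1/2)_+$ is full and $1/(m+1)\le d_\tau(k)\le1/m$ for all $\tau\in\T(B)$.
\end{defn}

\begin{NN}\label{det}
Put $W=\Aff(\T(B))/\overline{\rho_B(K_0(B))}$. With the quotient metric, this is a complete divisible group. The de la Harpe--Skandalis determinant \cite{HS} is a surjective homomorphism $\Det:U_\infty(B)_0\to W$, computed as $\frac1{2\pi i}\int\tau(y'(t)y(t)^*)\,dt$ along a path from $1$. By \cite{Th1}, its kernel is the closure $CU_\infty(B)$ of the commutator subgroup. Hence there is an exact sequence of abelian groups
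$$0\to W\to U_\infty(B)/CU_\infty(B)\stackrel{\Pi}{\to}K_1(B)\to0 ,$$
which splits because $W$ is divisible. This holds for every unital $C^*$-algebra. We write $\phi^\ddag$ for the map induced by a unital homomorphism $\phi$ on the middle groups. For algebras of stable rank one, the middle group is $U(B)/CU(B)$.
\end{NN}

\begin{NN}\label{seq}
Put $E=\ell^\infty(B)/c_0(B)$, and let $\iota:B\to E$ be the inclusion as constant sequences. For $x=(x_n)\in E$, set $\|x\|_2=\limsup_n\sup_{\tau\in\T(B)}\tau(x_n^*x_n)^{1/2}$. Let $J=\{x:\|x\|_2=0\}$ and $M=E/J$, so that
$$0\to J\stackrel{j}{\to}E\stackrel{q}{\to}M\to0$$
is exact. If $\T(B)=\emptyset$, then $J=E$ and $M=0$.

Let $\bA=\ell^\infty(\Aff(\T(B)))/c_0(\Aff(\T(B)))$. The formula $\wh x=(\wh{x_n})$ defines a positive bounded trace on $E$ and on $M$, with values in the complexification of $\bA$. A \emph{limit trace} is a functional $x\mapsto\lim_\omega\tau_n(x_n)$, where $\tau_n\in\T(B)$ and $\omega$ is a free ultrafilter. Limit traces determine the norm and order of $\bA$. Also, $\|x\|_2$ is the supremum of $\|x\|_{2,\tau}=\tau(x^*x)^{1/2}$ over limit traces.

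We often use the following \emph{diagonal argument}. Consider countably many bounded unknowns in $E$ or $M$, and countably many conditions on them, measured in the norm of $E$, in $\|\cdot\|_2$, or in $\bA$. If any finitely many conditions can be met within any tolerance, then all can be met exactly. Indeed, one uses the $m$-th approximate solution on the coordinates $n_m\le n<n_{m+1}$, where $n_m$ increases fast enough. Membership in $J$ is such a condition. By the Choi--Effros theorem, an unknown may also be a c.p.c. map defined on $A$.
\end{NN}

\begin{NN}\label{kk}
For non-separable $D$, the group $KK(A,D)$ is the inductive limit over separable subalgebras of $D$. As $A$ is amenable, extensions in the second variable give six-term exact sequences; see \cite[Appendix B]{CGSTW}. Two homomorphisms $\phi,\psi:A\to C$ which agree modulo an ideal $I$ have a class $[\phi,\psi]\in KK(A,I)$. It is natural, and its image in $KK(A,C)$ is $[\phi]-[\psi]$.

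Let $\uK$ denote $K$-theory with coefficients in $\Z$ and all $\Z/n\Z$, with the Bockstein operations $\Lambda$. Suppose that $A$ satisfies the UCT. Then the UCT sequence holds for every $D$, and
$$KK(A,D)\to KL(A,D):=\Hom_\Lambda(\uK(A),\uK(D))$$
is surjective \cite{DL}, \cite[Theorem 8.5]{CGSTW}. For separable $D$, the kernel of this map is the closure of zero in $KK(A,D)$ \cite{Da}.
\end{NN}

\begin{NN}\label{abs}
Fix a countable family $(\pi_l)$ of pairwise inequivalent irreducible representations of $A$ whose direct sum is faithful. Let $\sigma:A\to B(\cH)$ be the direct sum of countably infinitely many copies of each $\pi_l$. Thus $\sigma\cong\sigma\oplus\sigma$. Inner products are linear in the second variable.

For a separable $C^*$-algebra $D$, put $Y_0=(\cH\oplus\cH)\otimes D$ and $\gamma=(\sigma\oplus0)\otimes1:A\to\mathcal L(Y_0)$. By Kasparov's theorem \cite{Ka1}, $\gamma$ is absorbing. We use three standard consequences, in which $X$ is a countably generated Hilbert $D$-module.
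\begin{enumerate}
\item[(K1)] \cite{DE,Da} Let $\alpha,\alpha':A\to\mathcal L(X)$ be homomorphisms which agree modulo $\cK(X)$, and whose class lies in the closure of zero in $KK(A,D)$. Then there are unitaries $U_n\in1+\cK(X\oplus Y_0)$ with $\|U_n(\alpha\oplus\gamma)(a)U_n^*-(\alpha'\oplus\gamma)(a)\|\to0$ for all $a\in A$.
\item[(K2)] \cite{Th2} Every element of $KK(A,D)$ is the class of a pair $(\Phi,\gamma)$, where $\Phi:A\to\mathcal L(Y_0)$ is a homomorphism agreeing with $\gamma$ modulo $\cK(Y_0)$.
\item[(K3)] \cite{Ka2} Let $\mu:A\to\mathcal L(X)$ be c.p.c. and multiplicative modulo $\cK(X)$, with class zero in $KK^1(A,D)$. Then $\mu\oplus\gamma$ agrees with a homomorphism modulo $\cK(X\oplus Y_0)$.
\end{enumerate}
\end{NN}

A map $r:\mathbb N\to\mathbb N$ with $r(n)\to\infty$ induces a unital endomorphism $r^*(x_n)=(x_{r(n)})$ of $E$.

\begin{thm}[Theorem 4.3 of \cite{Ga1}]\label{repar}
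Let $\phi:A\to E$ be a homomorphism which is unitarily equivalent to $r^*\circ\phi$ for every such $r$. Then $\phi$ is unitarily equivalent to $\iota\circ\phi_0$ for some homomorphism $\phi_0:A\to B$.
\end{thm}

\section{Maps into the tracial quotient}

In this section we assume $\T(B)\ne\emptyset$, since otherwise there is nothing to prove.

\begin{lem}\label{comp}
Let $p\in M$ be a projection, and let $b,b'\in M$ be positive contractions with $b'b=b$ and $\wh p\le\wh b$. Then there is $x\in M$ with $x^*x=p$ and $b'x=x$.
\end{lem}

\begin{proof}
Lift $p$ and $b$ to sequences of positive contractions $(p_n)$ and $(b_n)$. Fix $m$, take $k$ as in (D), and let $0<\delta<1/(m+1)$. For large $n$ and all $\tau\in\T(B)$,
$$d_\tau((p_n-1/2)_+)\le\tau(p_n)+2\tau(p_n-p_n^2)<\tau(b_n)-\delta+\tfrac1{m+1}\le d_\tau((b_n-\delta)_+\oplus k).$$
Let $g:[0,1]\to[0,1]$ be continuous, zero on $[0,2/3]$, with $g(1)=1$. By (C), there are $x_n,y_n\in B$ with
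$$x_n^*x_n+y_n^*y_n=g(p_n),\qquad x_nx_n^*\in\her((b_n-\delta)_+),\qquad y_ny_n^*\in\her(k).$$
The contraction $x=(x_n)\in M$ satisfies $\min(b/\delta,1)x=x$, hence $b'x=x$. Moreover $\|p-x^*x\|_2^2\le1/m$. Now apply the diagonal argument.
\end{proof}

\begin{lem}\label{ranks}
Every positive element of $\bA$ equals $\wh p$ for a projection $p$ in some $M_N(M)$.
\end{lem}

\begin{proof}
By taking direct sums, we may assume that the element is at most $1$. The functions $\wh c$, for $c\in B$ with $0\le c\le1$, are dense in the order interval $[0,1]$ of $\Aff(\T(B))$ \cite{CP}. So it suffices, given such a $c$ and $m\ge1$, to find a positive contraction $e\in M_2(B)$ with $\|\wh e-\wh c\|\le3/m$ and $\tau(e-e^2)\le3/m$ for all $\tau$.

Put $x=\sum_{l=1}^m[(c-l/m)_+]$ and $x'=\sum_{l=2}^{m+1}[(c-l/m)_+]$. Then $x'\ll x$, $d_\tau(x)\le m\tau(c)$ and $d_\tau(x')\ge m\tau(c)-2$. Choose $a$ with $m[a]\le x$ and $x'\le(m+1)[a]$. Then
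$$\tau(c)-3/m<d_\tau(a)\le\tau(c)\quad\text{for all }\tau .$$
By compactness of $\T(B)$, there is a continuous $0\le g\le1$, vanishing near $0$, with $\tau(g(a))>\tau(c)-3/m$ for all $\tau$. By (C), $a\precsim1_2$, so $g(a)=z^*z$ with $e=zz^*\in M_2(B)$. Then $\tau(c)-3/m<\tau(e)\le d_\tau(e)\le\tau(c)$. Finally, $\tau(e-e^2)\le d_\tau(e)-\tau(e)$.
\end{proof}

\begin{NN}\label{conseq}
These two lemmas have the following immediate consequences.
\begin{enumerate}
\item Projections over $M$ satisfy $p\precsim p'$ if $\wh p\le\wh{p'}$, and $p\sim p'$ if $\wh p=\wh{p'}$. Hence the trace is an isomorphism $K_0(M)\cong\bA$.
\item Let $F$ be finite dimensional. Every positive $\bA$-valued trace on $F$ of total mass at most $1$ is induced by a homomorphism $F\to M$, which is unique up to unitary equivalence.
\item If $b,b'\in M$ are positive contractions with $b'b=b$, then there is a projection $Q\in M$ with $b'Q=Q$ and $\wh Q=\wh b$.
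\end{enumerate}
\end{NN}

\begin{lem}\label{finspec}
Let $p\in M$ be a projection. The self-adjoint elements of finite spectrum are $\|\cdot\|_2$-dense in the self-adjoint part of $pMp$.
\end{lem}

\begin{proof}
Let $0\le a\le p$ and $N\ge1$. Put $a_l=\min(1,(Na-l+1)_+)$ for $1\le l\le N$. Then $a_la_{l+1}=a_{l+1}$ and $\sum_la_l=Na$.

We construct projections $p=P_1\ge\dots\ge P_N$ with $P_la_l=a_l$ and $\wh{P_{l+1}}=\wh{a_l}$. Given $P_l$, apply \ref{conseq}(3) to $b=P_l-a_l$ and $b'=P_l-a_{l+1}$. The resulting projection $Q$ satisfies $Q\le P_l$ and $Qa_{l+1}=0$. Put $P_{l+1}=P_l-Q$.

The element $a'=\frac1N\sum_lP_l$ has finite spectrum, $0\le a'-a\le1$, and $\wh{a'}-\wh a\le1/N$. So $\|a'-a\|_2^2\le1/N$.
\end{proof}

\begin{lem}\label{sym}
Let $F\subset M$ be a finite dimensional $C^*$-subalgebra and let $G\subset M$ be finite. There is a self-adjoint unitary $s\in M\cap F'$ with $\wh{sg}=0$ for all $g\in G$.
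\end{lem}

\begin{proof}
We first prove the following by induction on $m$. For any projection $p$ and self-adjoint $g_1,\dots,g_m\in pMp$, there is a self-adjoint unitary $s$ of $pMp$ with $\wh s=0$ and $\wh{sg_l}=0$ for all $l$.

For $m=0$, split $p$ into two projections of equal trace and take their difference. For the inductive step, use Lemma \ref{finspec} to approximate $g_m$ within $\ep$ in $\|\cdot\|_2$ by $\sum_it_ip_i$, where the projections $p_i$ sum to $p$. Choose $s_i\in p_iMp_i$ for the elements $p_ig_lp_i$ with $l<m$, and put $s=\sum_is_i$. Then $\wh s=0$, $\wh{sg_l}=0$ for $l<m$, and $\|\wh{sg_m}\|\le\ep$. The diagonal argument completes the induction.

For the lemma we may assume $1\in F$. Let $e^l_{ij}$ be matrix units for $F$. In the corner of $e^l_{11}$, choose $s_l$ for the real and imaginary parts of the elements $\sum_ie^l_{1i}ge^l_{i1}$, $g\in G$. Then $s=\sum_{l,i}e^l_{i1}s_le^l_{1i}$ is as required.
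\end{proof}

\begin{defn}
Let $\cF\subset A$ be a finite set of contractions. A \emph{model} consists of a finite dimensional algebra $F$, a unital completely positive map $P:A\to F$, and a c.p.c. order zero map $\eta:F\to A$. Its \emph{error} on $\cF$ is the positive element
$$z=1-\eta(1)+\sum_{x\in\cF}\Big(|x-\eta(P(x))|^2+\eta\big(P(x^*x)-P(x)^*P(x)\big)\Big)\in A .$$
\end{defn}

\begin{lem}\label{models}
Suppose that $\T(A)\ne\emptyset$. For every $\cF$ and $\ep>0$, there are models $(F_n,P_n,\eta_n)$, $1\le n\le L$, with errors $z_n$, and weights $t_n>0$ of sum $1$, such that $\sum_nt_n\tau(z_n)<\ep$ for all $\tau\in\T(A)$.
\end{lem}

\begin{proof}
Fix $\tau\in\T(A)$. By Connes' theorem \cite{Co}, there is a unital finite dimensional $F\subset\pi_\tau(A)''$ which almost contains $\pi_\tau(\cF)$ in $\|\cdot\|_{2,\tau}$. Let $P$ be $\pi_\tau$ followed by the trace preserving expectation onto $F$. The inclusion $F\subset\pi_\tau(A)''\subset A^{**}$ is a strong$^*$ limit of c.p.c. order zero maps $\eta:F\to A$ \cite[Lemma 1.1]{HKW}. Thus some model has $\tau(z)<\ep$.

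Suppose that the convex hull of all the functions $\wh z$ missed the open convex set $\{f\in\Aff(\T(A)):\max f<\ep\}$. A separating functional would be positive, hence a multiple of evaluation at some $\tau$. Then $\tau(z)\ge\ep$ for all models, a contradiction.
\end{proof}

\begin{lem}\label{local}
Let $\phi,\psi:A\to M$ be unital homomorphisms with $\wh{\phi(a)}=\wh{\psi(a)}$ for all $a$. Let $z$ be the error of a model $(F,P,\eta)$ on $\cF$, and let $G\subset M$ be finite. There is a unitary $w\in M$ with $\wh{wg}=0$ for $g\in G$ such that, for all $x\in\cF$ and all limit traces $\tau$,
$$\|w\phi(x)-\psi(x)w\|_{2,\tau}^2\le64\,\tau(\phi(z)).$$
\end{lem}

\begin{proof}
Put $\zeta=\phi\circ\eta$ and $h=\zeta(1)$. Let $f_0(t)=(2t-1)_+$ and $f_1(t)=\min(2t,1)$. Using order zero functional calculus \cite{WZ}, put $\zeta_0=f_0(\zeta)$ and $\zeta_1=f_1(\zeta)$. Let $e^l_{ij}$ be matrix units for $F$. By \ref{conseq}(3), there are projections $Q_l$ with $\zeta_1(e^l_{11})Q_l=Q_l$ and with the same trace as $\zeta_0(e^l_{11})$. Then
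$$\alpha(e^l_{ij})=\zeta_1(e^l_{i1})Q_l\zeta_1(e^l_{1j})$$
defines a homomorphism $\alpha:F\to M$. It satisfies $\alpha(y)=\zeta_1(y)\alpha(1)$ and $\wh{\alpha(1)}=\wh{f_0(h)}$.

We have $1-f_0(t)\le2(1-t)$ and $0\le f_1(t)-t\le1-t$ on $[0,1]$. So, for a contraction $y\in F$,
$$\|\zeta(y)-\alpha(y)\|_{2,\tau}\le\|1-\alpha(1)\|_{2,\tau}+\|f_1(h)-h\|_{2,\tau}\le3\,\tau(1-h)^{1/2}.$$
Hence $\|\phi(x)-\alpha(P(x))\|_{2,\tau}\le4\,\tau(\phi(z))^{1/2}$ for $x\in\cF$.

Construct $\beta$ from $\psi$ in the same way. The maps $\alpha$ and $\beta$ have the same trace, so $\beta=\Ad u\circ\alpha$ for a unitary $u$. By Lemma \ref{sym}, there is a unitary $s\in\beta(F)'$ with $\wh{sug}=0$ for $g\in G$. Take $w=su$, which intertwines $\alpha$ and $\beta$.
\end{proof}

The unitaries just obtained are good intertwiners only on average over the models. We combine them by a product of small rotations, in which the first order errors are orthogonal.

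\begin{lem}\label{quarter}
Let $\phi,\psi$ be as in Lemma \ref{local}, let $g\in M$, and let $y\in M_+$. There is a contraction $w\in M$ such that
$$w\phi(a)=\psi(a)w\ \ (a\in A),\qquad\wh{wg}=0,\qquad\wh{w^*wy}\ge\tfrac14\wh y .$$
\end{lem}

\begin{proof}
Fix $\cF$ and $\ep$, and take models and weights from Lemma \ref{models}. In $M_2(M)$, put
$$\bar x=\phi(x)\oplus\psi(x),\qquad Z=1\oplus(-1),\qquad Y=y\oplus0,\qquad G=\begin{pmatrix}0&g\\0&0\end{pmatrix}.$$
Let $s_n=(t_n/2)^{1/2}$ and $c_n=(1-t_n/2)^{1/2}$. Starting from $U_0=1$, we define unitaries
$$U_n=R_nU_{n-1},\qquad R_n=c_n+is_nH_n,\qquad H_n=\begin{pmatrix}0&w_n^*\\w_n&0\end{pmatrix}.$$
Write $D_n(x)=U_n\bar xU_n^*-\bar x$. The unitary $w_n$ is given by Lemma \ref{local} for the $n$-th model. We choose it so that $H_nT$ has trace zero for each $T$ among the finitely many elements
\begin{equation}\label{choice}
U_{n-1}G,\qquad U_{n-1}YU_{n-1}^*Z,\qquad D_{n-1}(x)^*\bar x-\bar xD_{n-1}(x)^*\quad(x\in\cF).
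\end{equation}
This is possible, since it suffices that $w_nT_{12}$ and $w_nT_{21}^*$ have trace zero. Let $w$ be the $(2,1)$ entry of $U_L$.

By \eqref{choice}, $\wh{U_nG}=c_n\wh{U_{n-1}G}$. Since $\wh G=0$, we get $\wh{wg}=\wh{U_LG}=0$.

Next, $H_nZ=-ZH_n$ gives $R_n^*ZR_n=Z(1-t_n+2ic_ns_nH_n)$. So \eqref{choice} shows that the trace of $U_LYU_L^*Z$ is $\prod_n(1-t_n)\,\wh y$. This trace also equals $\wh y-2\wh{w^*wy}$. Since $\prod_n(1-t_n)\le e^{-1}<1/2$, we get $\wh{w^*wy}\ge\wh y/4$.

Finally, fix $x\in\cF$ and a limit trace $\tau$. Put $e_n=\|D_n(x)\|_{2,\tau}$ and $\delta_n=\|[\bar x,H_n]\|_{2,\tau}$, so that $\delta_n^2\le128\,\tau(\phi(z_n))$. We have $R_n^*D_n(x)R_n=D_{n-1}(x)-S$, where
$$S=R_n^*\bar xR_n-\bar x=s_n^2(H_n\bar xH_n-\bar x)+ic_ns_n[\bar x,H_n],\qquad\|S\|_{2,\tau}=s_n\delta_n .$$
By \eqref{choice}, $\tau(D_{n-1}(x)^*[\bar x,H_n])=0$. Therefore
$$e_n^2\le e_{n-1}^2+s_n^2\delta_n^2+2s_n^2e_{n-1}\delta_n\le(1+t_n/2)\,e_{n-1}^2+t_n\delta_n^2 .$$
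As $e_0=0$, it follows that $e_L^2\le2\sum_nt_n\delta_n^2\le256\,\ep$. Thus $\|w\phi(x)-\psi(x)w\|_2\le16\sqrt\ep$ for $x\in\cF$. The diagonal argument finishes the proof.
\end{proof}

\begin{thm}\label{tracial}
Let $B\in\cP$.
\begin{enumerate}
\item Unital homomorphisms $\phi,\psi:A\to M$ with $\wh{\phi(a)}=\wh{\psi(a)}$ for all $a$ are unitarily equivalent.
\item For each unital positive linear map $\lambda:\Aff(\T(A))\to\bA$, there is a unital homomorphism $\theta:A\to M$ with $\wh{\theta(a)}=\lambda(\wh a)$ for all self-adjoint $a$.
\item $K_1(M)=0$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Let $v$ be a contraction with $v\phi(a)=\psi(a)v$ for all $a$. Put $b=1-v^*v$ and $b'=1-vv^*$. Then $b$ commutes with $\phi(A)$ and $b'$ commutes with $\psi(A)$. By the trace identity, the homomorphisms $A\otimes C([0,1])\to M$ given by $a\otimes f\mapsto\phi(a)f(b)$ and $a\otimes f\mapsto\psi(a)f(b')$ have the same trace. Apply Lemma \ref{quarter} to them, with $g=bv^*$ and $y=b^2$, to obtain $w$. Put
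$$v'=v+\tfrac12wb=v+\tfrac12b'^{1/2}wb^{1/2}.$$
This element intertwines $\phi$ and $\psi$. It is also a contraction. Indeed, let $\xi,\xi'$ be unit vectors in a faithful representation, and let $c=|\langle\xi',v\xi\rangle|$. Then $\|b^{1/2}\xi\|^2$ and $\|b'^{1/2}\xi'\|^2$ are at most $1-c^2$, so $|\langle\xi',v'\xi\rangle|\le c+(1-c^2)/2\le1$.

For each limit trace $\tau$, the choice of $w$ gives
$$\tau(1-v'^*v')\le\tau(b)-\tfrac1{16}\tau(b^2)\le\tau(b)-\tfrac1{16}\tau(b)^2 .$$
Iterating from $v=0$, we get contractive intertwiners $v_n$ with $\|1-v_n^*v_n\|_2\to0$. The diagonal argument gives an isometric intertwiner. It is unitary because the trace on $M$ is faithful.

(2) Take models and weights for $\cF$ and $\ep$. The composition of a trace with an order zero map is a trace \cite{WZ}. So by \ref{conseq}(2), there is a homomorphism $\alpha:\bigoplus_nF_n\to M$ with $\wh{\alpha(y)}=t_n\lambda(\wh{\eta_n(y)})$ for $y\in F_n$; here $\lambda$ is extended complex linearly. The map $\theta=\alpha\circ\bigoplus_nP_n$ is c.p.c. For $x\in\cF$, we have $\|\wh{\theta(x)}-\lambda(\wh x)\|\le\sqrt\ep$, and the positive contraction $\theta(x^*x)-\theta(x)^*\theta(x)$ has trace at most $\ep$. The diagonal argument gives a homomorphism with the prescribed trace. It is unital because $\theta(1)$ has trace $1$.

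(3) Passing to matrices, it suffices to consider a unitary $u\in M$. Take a partition of unity $(h_l)$ on the circle, subordinate to short arcs centred at points $e^{i\vartheta_l}$ with $|\vartheta_l|\le\pi$. Choose projections $p_l$ of sum $1$ with $\wh{p_l}=\wh{h_l(u)}$, and put $a=\sum_l\vartheta_lp_l$. For any finitely many $m\in\Z$, the traces of $e^{ima}$ and $u^m$ are close if the arcs are short enough. By the diagonal argument, there is a self-adjoint $a$ for which they agree for all $m$. By (1) for $C(\mathbb T)$, the unitary $u$ is conjugate to $e^{ia}$.
\end{proof}

\section{Absorption lemmas}

From now on $\T(B)$ may be empty.

\begin{defn}
A positive contraction $k\in J$ is \emph{completing} if $E$ is the only closed ideal $K$ of $E$ with $k\in K$ and $K+J=E$. If $k$ is completing, then so are $k\oplus0$ and $0\oplus k$ in $M_2(J)$.
\end{defn}

\begin{lem}\label{room}
\begin{enumerate}
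\item For each separable $S\subset J$, there is a positive contraction $f\in J$ with $fx=xf=x$ for $x\in S$.
\item If $y\in E$ is full, $f\in J_+$ and $m\ge1$, then there are $y_1,\dots,y_m\in yE$ with $y_i^*y_{i'}=\delta_{ii'}f$.
\item Completing elements exist.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Apply the diagonal argument to an approximate unit of $C^*(S)$.

(2) For some $\delta>0$, the element $(y^*y-\delta)_+$ is full. Let $(h_n)$ and $(f_n)$ be positive lifts of $y^*y$ and $f$. There is $L$ such that, for large $n$, we have $1\precsim(h_n-\delta)_+\otimes1_L$. So $(h_n-\delta)_+$ is full, of rank at least $1/L$. For $\ep>0$, the ranks of $(f_n-\ep)_+$ tend to zero uniformly. By (C), for large $n$ there is a row $z_n\in M_{1,m}(B)$ with
$$z_n^*z_n=(f_n-2\ep)_+\otimes1_m\quad\text{and}\quad z_nz_n^*\in\her((h_n-\delta)_+).$$
The row $c=(\max(h_n,\delta)^{-1/2}z_n)_n$ has norm at most $(\|f\|/\delta)^{1/2}$, and $c^*y^*yc=(f-2\ep)_+\otimes1_m$. The diagonal argument removes $\ep$, and we take the entries of $yc$.

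(3) Let $k_n$ be given by (D) for $m=n$, and put $k=(k_n)\in J$. Suppose that $k\in K$ and $K+J=E$. Then $K$ contains a positive contraction $(g_n)$ which lifts $1\in M$. Hence $d_\tau((g_n-1/2)_+)\to1$ uniformly in $\tau$. Since $(k_n-1/2)_+$ is full, (C) gives, for large $n$,
$$1\precsim(g_n-1/2)_+\oplus(g_n-1/2)_+\oplus(k_n-1/2)_+ .$$
So $1=c_n^*(g_n\oplus g_n\oplus k_n)c_n$ for columns $c_n$ of norm at most $\sqrt2$. Thus $1\in K$.
\end{proof}

\begin{defn}\label{system}
Let $\mu:A\to E$ be c.p.c. and let $f\in J$ be a positive contraction. A \emph{system for $\mu$ over $f$} is a linear map $v:\cH\to J$ such that
$$v(\xi)^*v(\xi')=\langle\xi,\xi'\rangle f\quad\text{and}\quad\mu(a)v(\xi)=v(\sigma(a)\xi)\qquad(a\in A,\ \xi,\xi'\in\cH).$$
Given the first identity, the second follows from
\begin{equation}\label{coeff}
v(\xi)^*\mu(a)v(\xi')=\langle\xi,\sigma(a)\xi'\rangle f .
\end{equation}
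To see this, expand $|\mu(a)v(\xi)-v(\sigma(a)\xi)|^2$ and use $\mu(a)^*\mu(a)\le\mu(a^*a)$. It is enough to define $v$, and to check the first identity and \eqref{coeff}, on an orthonormal basis. If $k$ is a positive contraction with $fk=k$, then $v(\cdot)k^{1/2}$ is a system over $k$.

For c.p.c. maps $\mu,\mu':A\to E$, let $I(\mu,\mu')$ be the closed ideal of $C^*(\mu(A),\mu'(A))$ generated by the elements $\mu(a)-\mu'(a)$ and $\mu(ab)-\mu(a)\mu(b)$. It is separable, and it annihilates the range of any common system for $\mu$ and $\mu'$.
\end{defn}

\begin{lem}\label{copies}
Let $\mu,\mu':A\to E$ be c.p.c. Suppose that one of the following holds:
\begin{enumerate}
\item $\mu=\mu'$ is a full homomorphism;
\item $q\circ\mu=q\circ\mu'$ is a full homomorphism, and $\mu,\mu'$ have a common system over a completing element.
\end{enumerate}
Then $\mu$ and $\mu'$ have a common system over every positive contraction $f\in J$.
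\end{lem}

\begin{proof}
Put $I=I(\mu,\mu')$ and $R=\{y\in E:Iy=0\}$. This is a right ideal, invariant under $\mu(A)$. On it, $\mu$ and $\mu'$ give the same multiplicative left action of $A$.

We claim that $\mu(a)R$ contains a full element for each nonzero $a\in A_+$. In case (1), $R=E$ and this is clear. In case (2), $I\subset J$, so there is a positive contraction $e\in J$ with $1-e\in R$. Let $v$ be the given system, over $k$ say, and choose $\xi$ with $\langle\xi,\sigma(a)\xi\rangle>0$. Put $r=(1-e)^2+v(\xi)v(\xi)^*\in R$. The closed ideal generated by $\mu(a)r$ contains $\mu(a)r\mu(a)$, and hence both $\mu(a)(1-e)$ and $\mu(a)v(\xi)$. So it maps onto $M$ and contains $k$. It is therefore $E$, which proves the claim.

Let $\Omega_l$ be a unit vector for $\pi_l$, with vector state $\omega_l$. Fix $L$, $m$, $\ep>0$ and a finite self-adjoint set $\mathcal G\subset A$. There are positive $a_1,\dots,a_L\in A$ of norm one with
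\begin{equation}\label{excise}
\|a_lxa_{l'}-\delta_{ll'}\omega_l(x)a_l^2\|<\ep\qquad(x\in\mathcal G).
\end{equation}
Indeed, by \cite[Proposition 2.2]{AAP}, each $\omega_l$ is excised by a net of positive norm one elements which decreases to its support projection in $A^{**}$. Since the states are inequivalent, $\omega_l(xa_{l'}^2x^*)\to0$ along the $l'$-th net when $l\ne l'$. So it suffices to choose $a_L,\dots,a_1$ in this order, far enough along their nets, and to let $a_l$ also excise the elements $xa_{l'}^2x^*$ for $l'>l$.

After a small perturbation by functional calculus, there are nonzero $b_l\in A_+$ with $a_lb_l=b_l$. By the claim and Lemma \ref{room}(2), there are $y_{l,1},\dots,y_{l,m}\in\mu(b_l)R$ with $y_{l,i}^*y_{l,i'}=\delta_{ii'}f$. Since $\mu(a_l)y_{l,i}=y_{l,i}$, \eqref{excise} gives
\begin{equation}\label{pureapprox}
\|y_{l,i}^*\mu(x)y_{l',i'}-\delta_{ll'}\delta_{ii'}\omega_l(x)f\|<\ep\qquad(x\in\mathcal G).
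\end{equation}

Choose an orthonormal basis of $\cH$ adapted to the decomposition of $\sigma$. By Kadison's transitivity theorem, a basis vector $\xi$ in the $i$-th copy of $\pi_l$ has the form $\pi_l(c)\Omega_l$ with $\|c\|\le1$. Put $v(\xi)=\mu(c)y_{l,i}\in R$. Take $L$, $m$ and $\mathcal G$ large. Then \eqref{pureapprox} shows that $v(\xi)^*v(\xi')=\langle\xi,\xi'\rangle f$ and \eqref{coeff} hold within $\ep$ for any prescribed finite sets of basis vectors and of elements $a$. The diagonal argument gives a system for $\mu$ with range in $R$. It is then a system for $\mu'$ as well.
\end{proof}

\begin{lem}\label{embed}
Let $\mu,\mu'$ be as in Lemma \ref{copies}, and put $I=I(\mu,\mu')$. Let $D$ be a separable $C^*$-algebra with $I\subset D\subset J$. Consider the Hilbert $D$-modules $X=\overline{ID}$ and $Y=X\oplus Y_0$. Let $\mu_X$ be given by left multiplication, and put $\mu_Y=\mu_X\oplus\gamma$. Define $\mu'_X$ and $\mu'_Y$ similarly. There is an injective homomorphism $\Theta:\cK(Y)\to M_2(J)$ with the following properties.
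\begin{enumerate}
\item $(\mu(a)\oplus0)\Theta(T)=\Theta(\mu_Y(a)T)$ for $a\in A$ and $T\in\cK(Y)$, and likewise for $\mu'$.
\item Each $x\in I$ acts as a compact operator $x_X$ on $X$, and $x\oplus0=\Theta(x_X\oplus0)$.
\item If $\Phi:A\to\mathcal L(Y)$ is a homomorphism agreeing with $\mu_Y$ modulo $\cK(Y)$, then
$$\phi(a)=(\mu(a)\oplus0)+\Theta(\Phi(a)-\mu_Y(a))$$
defines a full homomorphism $A\to M_2(E)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $k$ be completing, and let $f\in J$ be a positive contraction which acts as a unit on $D$ and on $k$. Take a common system over $f$. Since $\sigma\cong\sigma\oplus\sigma$, it yields two common systems $v,v'$ over $f$ with $v(\xi)^*v'(\xi')=0$ for all $\xi,\xi'$. Both are annihilated by $I$, and so are orthogonal to $X$. Therefore
$$\big(x,\ (\xi\otimes d)\oplus(\xi'\otimes d')\big)\mapsto\begin{pmatrix}x+v(\xi)d\\v(\xi')d'\end{pmatrix}$$
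preserves inner products, and identifies $Y$ with a module of columns over $J$. Under this identification, $\mu(a)\oplus0$ acts as $\mu_Y(a)$, and $\mu'(a)\oplus0$ acts as $\mu'_Y(a)$. Let $\Theta$ be the resulting isomorphism of $\cK(Y)$ onto the closed span of $YY^*$. Then (1) is clear. Statement (2) holds because $I\subset X$ and $I$ is the closed span of $II^*$.

In (3), the map $\phi$ is linear and self-adjoint. By (1) and (2), $\phi(ab)-\phi(a)\phi(b)$ lies in $\Theta(\cK(Y))$. It acts on $Y$ as $\Phi(ab)-\Phi(a)\Phi(b)=0$, so it is zero. The elements $v'(\xi)k^{1/2}\oplus0$ are annihilated by $\Theta(\cK(Y))$, and so form a system for $\phi$ over $k\oplus0$. Thus, for nonzero $a\in A_+$, the closed ideal generated by $\phi(a)$ contains $k\oplus0$. It also maps onto $M_2(M)$, because $q\circ\mu$ is full. So $\phi(a)$ is full.
\end{proof}

\section{Approximate unitary equivalence}

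In this section and the next, $A$ satisfies the UCT. We begin with maps which already agree modulo $J$.

\begin{lem}\label{pair}
Let $\phi,\psi:A\to E$ be full homomorphisms, not necessarily unital, with $q\circ\phi=q\circ\psi$. Suppose that $[\phi,\psi]\in KK(A,J)$ acts as zero on $\uK(A)$. Then there is $w\in E$ with $w^*w=\phi(1)$ and $w\phi(a)w^*=\psi(a)$ for all $a\in A$.
\end{lem}

\begin{proof}
We first arrange that $\phi$ and $\psi$ have a common system over a completing element $k$. Choose a positive contraction $f\in J$ with $fk=k$. By Lemma \ref{copies}(1), there are systems $v_\phi$ and $v_\psi$ over $f$ for the two maps. Let $(\xi_l)$ be an orthonormal basis of $\cH$. The contraction $\sum_{l\le n}v_\phi(\xi_l)v_\psi(\xi_l)^*\in J$ sends $v_\psi(\xi_l)k^{1/2}$ to $v_\phi(\xi_l)k^{1/2}$ for $l\le n$. Replace both systems by the corresponding systems over $k$. By the diagonal argument, there is a contraction $x\in J$ with $xv_\psi=v_\phi$. In the same way, there is a contraction $y\in J$ with $yv_\phi=v_\phi$.

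Consider the unitary
$$V_x=\begin{pmatrix}(1-x^*x)^{1/2}&-x^*\\x&(1-xx^*)^{1/2}\end{pmatrix}\in1+M_2(J),$$
and define $V_y$ likewise. Since $v_\psi(\xi)^*(1-x^*x)v_\psi(\xi)=0$, and similarly for $y$, we have
$$V_x(v_\psi\oplus0)=\begin{pmatrix}0&0\\v_\phi&0\end{pmatrix}=V_y(v_\phi\oplus0).$$
Put $V=V_y^*V_x$. Then $v_\phi\oplus0$ is a common system over $k\oplus0$ for $\phi\oplus0$ and $\Ad V\circ(\psi\oplus0)$. This pair has the same class as $(\phi,\psi)$, because $V\in1+M_2(J)$. If $w'$ satisfies the conclusion for the new pair, then $V^*w'$ lies in the upper left corner and satisfies it for $(\phi,\psi)$. So, replacing $B$ by $M_2(B)$, we may assume that case (2) of Lemma \ref{copies} holds.

Put $I=I(\phi,\psi)$. Since $\uK(A)$ is countable, there is a separable $D$, with $I\subset D\subset J$, such that the image of $[\phi,\psi]\in KK(A,I)$ in $KK(A,D)$ acts as zero on $\uK(A)$. By \ref{kk}, this image lies in the closure of zero. In the notation of Lemma \ref{embed}, it is the class of $(\phi_X,\psi_X)$, because $X=I\otimes_ID$. By (K1), there are unitaries $U_n\in1+\cK(Y)$ with $U_n\phi_Y(a)U_n^*\to\psi_Y(a)$ for all $a$. Put $u_n=1+\Theta(U_n-1)$. By Lemma \ref{embed}(1) and (2),
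$$u_n(\phi(a)\oplus0)u_n^*-\psi(a)\oplus0=\Theta\big(U_n\phi_Y(a)U_n^*-\psi_Y(a)\big)\to0 .$$
The contractions $w_n=\psi(1)(u_n)_{11}\phi(1)$ satisfy $w_n^*w_n\to\phi(1)$ and $w_n\phi(a)w_n^*\to\psi(a)$. Apply the diagonal argument.
\end{proof}

\begin{NN}
Let $W_\infty$ be the group of bounded sequences in the metric group $W$, modulo null sequences. It is divisible and contains $W$ as the constant sequences. The $\bA$-valued trace of $E$ has a de la Harpe--Skandalis determinant
$$\Delta:U_\infty(E)_0\to\bA/\wh{K_0(E)} ,$$
where $\wh{K_0(E)}$ is the image of $K_0(E)$ under the trace. It is a homomorphism which vanishes on all commutators in $U_\infty(E)$.
\end{NN}

\begin{lem}\label{KJ}
\begin{enumerate}
\item $\bA/\wh{K_0(E)}=W_\infty$, and $\Delta$ extends $\Det:U_\infty(B)_0\to W$.
\item The map $j_*$ is injective on $K_0(J)$ and bijective on each $K_i(J,\Z/n\Z)$. The map $[y]\mapsto\Delta(y)$ identifies the kernel of $j_*$ on $K_1(J)$ with $W_\infty$.
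\end{enumerate}
\end{lem}

\begin{proof}
(1) It suffices to show that $\wh{K_0(E)}$ consists of the classes of bounded sequences in $\rho_B(K_0(B))$. One inclusion follows by lifting projections. For the other, let $x\in K_0(B)$ with $\|\rho_B(x)\|\le N$. Write $x+(N+1)[1]=[p]-m[1]$, where $p$ is a full projection and $m\ge0$. By (C), $p\sim1_m\oplus p'$ for some projection $p'$. Then $\wh{p'}\le2N+1$, so $p'\precsim1_{2N+2}$. Thus $x+(N+1)[1]$ is the class of a projection in $M_{2N+2}(B)$. The matrix size depends only on $N$, so a sequence of such projections defines a projection over $E$.

(2) By \ref{conseq} and Theorem \ref{tracial}, $K_1(M)=0$ and $K_0(M)=\bA$ is a real vector space. Hence $K_*(M,\Z/n\Z)=0$. The first assertions follow by exactness. Also, the boundary map identifies $\bA/\wh{K_0(E)}$ with the kernel of $j_*$ on $K_1(J)$.

Let $y\in1+M_m(J)$ be a unitary whose class lies in this kernel. After enlarging $m$, join $1$ to $y$ by a piecewise smooth unitary path over $E$. Its image over $M$ is a loop. By Bott periodicity, the loop defines an element of $K_0(M)$. The trace of this element is the determinant of the path, and its boundary is $[y]$, up to a universal sign. This proves the last assertion.
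\end{proof}

\begin{NN}\label{dinv}
For a homomorphism $\phi:A\to M_N(E)$ and $u\in U_m(A)$, let $\tilde\phi(u)=\phi(u)+1-\phi(1_m)$. Suppose that $\phi$ and $\psi$ induce the same map $\uK(A)\to\uK(E)$. Define
$$d(\phi,\psi)(u)=\Delta\big(\tilde\phi(u)\tilde\psi(u)^*\big)\in W_\infty\qquad(u\in U_\infty(A)).$$
This is unchanged if we add zero blocks to the maps or conjugate either one by a unitary. Hence it is also unchanged if $\phi$ is replaced by $w\phi(\cdot)w^*$, where $w^*w=\phi(1)$.

Suppose in addition that $\phi$ and $\psi$ agree modulo $M_N(J)$, and put $x=[\phi,\psi]$. Then $j_*x$ acts as zero on $\uK(A)$. By Lemma \ref{KJ}, $x$ acts as zero on $K_0(A)$ and on all $K_i(A,\Z/n\Z)$, and it maps $K_1(A)$ into $W_\infty\subset K_1(J)$ by
$$x([u])=[\tilde\phi(u)\tilde\psi(u)^*]=d(\phi,\psi)(u).$$
Each torsion element of $K_1(A)$ is the Bockstein image of an element of some $K_0(A,\Z/n\Z)$. So $x$ also vanishes on $\Tor(K_1(A))$.
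\end{NN}

\begin{thm}\label{sequniq}
Let $\phi,\psi:A\to E$ be unital full homomorphisms which induce the same map on $\uK(A)$ and satisfy $\wh{\phi(a)}=\wh{\psi(a)}$ for all $a$. Then $d(\phi,\psi)$ factors through a homomorphism $K_1(A)/\Tor(K_1(A))\to W_\infty$. It vanishes if and only if $\phi$ and $\psi$ are unitarily equivalent.
\end{thm}

\begin{proof}
By Theorem \ref{tracial}(1), $q\circ\phi=\Ad u\circ q\circ\psi$ for a unitary $u\in M$. Lift $u\oplus u^*$ to a unitary $U\in M_2(E)$; if $M=0$, take $U=1$. The full homomorphisms $\phi\oplus0$ and $\Ad U\circ(\psi\oplus0)$ agree modulo $M_2(J)$. The first assertion now follows from \ref{dinv}.

If $d(\phi,\psi)=0$, then by \ref{dinv} the class of this pair acts as zero on $\uK(A)$. Lemma \ref{pair} gives a partial isometry $w\in M_2(E)$ intertwining the pair. Both support projections of $U^*w$ equal $1\oplus0$, so $U^*w$ is a unitary of $E$ conjugating $\phi$ to $\psi$. The converse is clear.
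\end{proof}

\begin{thm}\label{main}
Let $A$ be a unital separable amenable $C^*$-algebra which satisfies the UCT. Let $B$ be a unital pure $C^*$-algebra whose quasitraces are traces. Let $\phi,\psi:A\to B$ be unital full homomorphisms. There are unitaries $u_n\in B$ with
$$\lim_{n\to\infty}u_n^*\phi(a)u_n=\psi(a)\quad\text{for all }a\in A$$
if and only if
$$[\phi]=[\psi]\ \text{in}\ KL(A,B),\qquad\phi_\sharp=\psi_\sharp\quad\text{and}\quad\phi^\ddag=\psi^\ddag .$$
\end{thm}

\begin{proof}
The three invariants are unchanged under approximate unitary equivalence. Conversely, suppose that they agree. The maps $\iota\circ\phi$ and $\iota\circ\psi$ satisfy the hypotheses of Theorem \ref{sequniq}. For $u\in U_\infty(A)$, we have $\phi(u)\psi(u)^*\in CU_\infty(B)$, so $d(\iota\circ\phi,\iota\circ\psi)=0$ by Lemma \ref{KJ}(1). Thus the two maps are conjugate by a unitary of $E$. Lift it to a sequence of unitaries of $B$.
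\end{proof}

\begin{cor}\label{cor1}
Let $A$ and $B$ be as in Theorem \ref{main}.
\begin{enumerate}
\item If $A$ or $B$ is simple, then \eqref{inv} classifies all unital monomorphisms $A\to B$ up to approximate unitary equivalence.
\item If $K_1(A)$ is a torsion group, or $\rho_B(K_0(B))$ is dense in $\Aff(\T(B))$, then the condition $\phi^\ddag=\psi^\ddag$ may be omitted in Theorem \ref{main}.
\end{enumerate}
\end{cor}

\begin{proof}
In (1), fullness is automatic. In (2), $d(\iota\circ\phi,\iota\circ\psi)$ takes values in $W$ and factors through $K_1(A)/\Tor(K_1(A))$. One of these two groups is zero.
\end{proof}

\begin{rem}
Fullness cannot be replaced by injectivity. Let $h\in\mathcal O_2$ have spectrum $[0,1]$. The unital monomorphisms $C([0,1])\to\mathcal O_2\oplus\mathcal O_2$ sending the identity function to $(h,0)$ and to $(0,h)$ have the same invariants, but are not approximately unitarily equivalent. Some regularity of $B$ is also needed: by \cite{Pa}, the two canonical embeddings of $\mathcal Z$ into $\mathcal Z*_{\mathbb C}\mathcal Z$ are not approximately unitarily equivalent.
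\end{rem}

\section{The range of the invariant}

We first construct homomorphisms into matrix algebras over $E$. We then make them unital, and finally move them into $B$.

\begin{lem}\label{lift}
Let $\theta:A\to M$ be a full homomorphism with $[\theta]\in q_*KK(A,E)$. Then $\theta\oplus0$ lifts to a full homomorphism $A\to M_4(E)$.
\end{lem}

\begin{proof}
Let $k$ be completing, and let $f\in J$ be a positive contraction with $fk=k$. By Lemma \ref{room}(2) and the diagonal argument, there is a sequence $(v_l)$ in $J$ with $v_l^*v_{l'}=\delta_{ll'}f$. Let $(\xi_l)$ be an orthonormal basis of $\cH$, and put $v(\xi_l)=v_lk^{1/2}$. The c.p.c. map
$$a\mapsto\sum_{l,l'\le n}\langle\xi_l,\sigma(a)\xi_{l'}\rangle v_lv_{l'}^*$$
satisfies \eqref{coeff}, over $k$, on the first $n$ basis vectors. By the diagonal argument, there is a c.p.c. map $\mu_0:A\to J$ for which $v$ is a system over $k$.

Let $\mu_1:A\to E$ be a c.p.c. lift of $\theta$, and put $\mu=\mu_1\oplus\mu_0$. This map lifts $\theta\oplus0$ and has a system over $0\oplus k$. So Lemma \ref{embed} applies to $\mu=\mu'$, with $M_2(B)$ in place of $B$.

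Put $I=I(\mu,\mu)$. The map $\mu$ defines an element of $KK^1(A,I)$. By naturality, its image in $KK^1(A,M_2(J))$ is the boundary of $[\theta\oplus0]$, which is zero by hypothesis. Hence its image in $KK^1(A,D)$ is zero for some separable $D$ with $I\subset D\subset M_2(J)$. That image is the class of $\mu_X$. By (K3), $\mu_Y$ is a compact perturbation of a homomorphism. Apply Lemma \ref{embed}(3).
\end{proof}

\begin{lem}\label{twist}
Let $\phi:A\to E$ be a full homomorphism, and let $x\in KK(A,J)$. There is a full homomorphism $\psi:A\to M_2(E)$ which agrees with $\phi\oplus0$ modulo $M_2(J)$ and satisfies $[\psi,\phi\oplus0]=x$.
\end{lem}

\begin{proof}
The class $x$ comes from $KK(A,D)$ for a separable $D\subset J$. By (K2), it is represented by a pair $(\Phi,\gamma)$. Apply Lemma \ref{embed} with $\mu=\mu'=\phi$, so that $X=0$ and $Y=Y_0$. Let $\psi$ be given by part (3) of that lemma.

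The pair $(\psi,\phi\oplus0)$ has differences in $\Theta(\cK(Y))$ and acts on $Y$ as $(\Phi,\gamma)$. The embedding $\Theta$ comes from an identification of $Y$ with a module of columns over $J$ which preserves inner products. So, under the Morita equivalences $\cK(Y)\sim D$ and $M_2(J)\sim J$, it induces the same map on $KK$-groups as the inclusion $D\subset J$. Hence the class of the pair is $x$.
\end{proof}

\begin{lem}\label{unital}
Let $\phi:A\to M_N(E)$ be a full homomorphism with $q(\phi(1))=1\oplus0$ and $[\phi(1)]=[1]$ in $K_0(E)$. Then there is $w\in M_N(E)$ with $w^*w=\phi(1)$ and $ww^*=1\oplus0$. In particular, $w\phi(\cdot)w^*$ is a unital full homomorphism $A\to E$.
\end{lem}

\begin{proof}
The projections $\phi(1)$ and $1\oplus0$ define full homomorphisms from $\mathbb C$ which agree modulo $M_N(J)$. Their class in $KK(\mathbb C,J)=K_0(J)$ is zero, because $j_*$ is injective on $K_0(J)$. Apply Lemma \ref{pair} to the algebra $\mathbb C$.
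\end{proof}

\begin{defn}
An \emph{admissible pair} $(\kappa,\lambda)$ consists of an element $\kappa\in KL(A,B)$ and a unital positive linear map $\lambda:\Aff(\T(A))\to\Aff(\T(B))$ such that:
\begin{enumerate}
\item $\kappa([1_A])=[1_B]$;
\item $\lambda\circ\rho_A=\rho_B\circ\kappa$ on $K_0(A)$;
\item $\lambda(\wh a)(\tau)>0$ for all nonzero $a\in A_+$ and all $\tau\in\T(B)$.
\end{enumerate}
If $\phi$ is unital and full, then $([\phi],\phi_\sharp)$ is admissible.
\end{defn}

\begin{thm}\label{range}
Let $A$ and $B$ be as in Theorem \ref{main}, and let $(\kappa,\lambda)$ be an admissible pair.
\begin{enumerate}
\item There is a unital full homomorphism $\phi:A\to B$ with $[\phi]=\kappa$ and $\phi_\sharp=\lambda$.
\item Fix such a $\phi$. As $\psi$ runs over all such homomorphisms, $\psi^\ddag$ runs over exactly the maps $\phi^\ddag+h\circ\Pi$, where $h:K_1(A)\to W$ is a homomorphism vanishing on $\Tor(K_1(A))$.
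\end{enumerate}
Consequently, the approximate unitary equivalence classes of unital full homomorphisms inducing $(\kappa,\lambda)$ form a torsor under $\Hom(K_1(A)/\Tor(K_1(A)),W)$.
\end{thm}

\begin{proof}
Let $\mathcal S$ be the set of unital full homomorphisms $\phi:A\to E$ which induce $\iota_*\circ\kappa$ on $\uK(A)$ and satisfy $\wh{\phi(a)}=\lambda(\wh a)$ for self-adjoint $a$. It is invariant under all the maps $r^*$.

\emph{Step 1: $\mathcal S$ is not empty.} Let $\theta:A\to M$ be given by Theorem \ref{tracial}(2), or let $\theta=0$ if $M=0$. We check that $\theta$ is full. Given a nonzero $a\in A_+$, choose nonzero positive contractions $b,b'\in\her(a)$ with $b'b=b$. By compactness of $\T(B)$, we have $\lambda(\wh b)\ge1/N$ for some $N$. Lemma \ref{comp} then gives $1\precsim\theta(b')\otimes1_N$.

Lift $\kappa$ to $\tilde\kappa\in KK(A,B)$. Since $K_1(M)=0$ and $K_0(M)=\bA$ is divisible, the UCT gives $KK(A,M)=\Hom(K_0(A),\bA)$. Both $[\theta]$ and $q_*\iota_*\tilde\kappa$ correspond to $\lambda\circ\rho_A$, so they are equal. By Lemma \ref{lift}, $\theta\oplus0$ has a full lift $\phi_1$. By exactness, $\iota_*\tilde\kappa-[\phi_1]=j_*x$ for some $x\in KK(A,J)$. Lemma \ref{twist} gives a full lift of $\theta\oplus0$, in a larger matrix algebra, whose class is $\iota_*\tilde\kappa$. Lemma \ref{unital} turns it into an element of $\mathcal S$.

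\emph{Step 2: if $\phi\in\mathcal S$ and $h:K_1(A)\to W_\infty$ is a homomorphism vanishing on torsion, then $d(\psi,\phi)=h$ for some $\psi\in\mathcal S$.} Regard $W_\infty$ as a subgroup of $K_1(J)$, and extend $h$ by zero on the other summands of $\uK(A)$. This extension commutes with the Bockstein operations. Indeed, the image of $h$ lies in a divisible group, so it is killed by $K_1(J)\to K_1(J,\Z/n\Z)$. Also, $h$ kills the image of $K_0(A,\Z/n\Z)\to K_1(A)$, which is torsion. So the extension is induced by some $x\in KK(A,J)$, and $j_*x$ acts as zero on $\uK(A)$. Apply Lemma \ref{twist}, and then Lemma \ref{unital}. By \ref{dinv}, the resulting map $\psi$ has the required properties.

\emph{Step 3: descent to $B$.} Fix a splitting $s:K_1(B)\to U_\infty(B)/CU_\infty(B)$ of $\Pi$. For $u\in U_\infty(A)$, let $y_u\in U_\infty(B)$ represent $s(\kappa([u]))$. For $\phi\in\mathcal S$, define
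$$\delta_\phi(u)=\Delta(\phi(u)y_u^*)\in W_\infty .$$
This does not depend on the choice of $y_u$, and it is a homomorphism on $U_\infty(A)$. Moreover,
$$\delta_\phi-\delta_\psi=d(\phi,\psi)\quad\text{and}\quad\delta_{r^*\circ\phi}=r^*\circ\delta_\phi .$$

Suppose that $\psi\in\mathcal S$ and that $\delta_\psi$ takes values in $W$. Then $d(r^*\circ\psi,\psi)=0$ for all $r$. By Theorems \ref{sequniq} and \ref{repar}, $\psi$ is unitarily equivalent to $\iota\circ\psi_0$ for some homomorphism $\psi_0:A\to B$. The map $\psi_0$ is unital and full, and $(\psi_0)_\sharp=\lambda$.

We also have $[\psi_0]=\kappa$, because $\iota_*$ is injective on $\uK(B)$. To see this, let $C$ be $\mathbb C$ or an amenable coefficient algebra for $K_*(\cdot,\Z/n\Z)$. The inclusion of $B\otimes C$ in its own sequence algebra is injective on $K$-theory, and it factors through $E\otimes C$.

\emph{Proof of (1).} Take $\phi\in\mathcal S$. Let $G$ be the subgroup of $U_\infty(A)$ consisting of the unitaries whose $K_1$-class is torsion. For $u\in G$, Theorem \ref{sequniq} gives $r^*(\delta_\phi(u))=\delta_\phi(u)$ for all $r$. A sequence in $W$ whose class is fixed by all $r^*$ is Cauchy. As $W$ is complete, $\delta_\phi(G)\subset W$.

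The group $G$ contains the commutator subgroup of $U_\infty(A)$, on which $\delta_\phi$ vanishes. Since $W$ is divisible, $\delta_\phi|_G$ extends to a homomorphism $\delta:U_\infty(A)\to W$. The difference $\delta-\delta_\phi$ factors through $U_\infty(A)/G=K_1(A)/\Tor(K_1(A))$. By Step 2, there is $\psi\in\mathcal S$ with $\delta_\psi=\delta$. Step 3 now applies.

\emph{Proof of (2).} For two such maps $\phi,\psi:A\to B$, we have $\psi^\ddag(\bar u)-\phi^\ddag(\bar u)=d(\iota\circ\psi,\iota\circ\phi)(u)\in W$. By Theorem \ref{sequniq}, this difference has the stated form.

Conversely, let $h$ be given. Step 2 provides $\psi\in\mathcal S$ with $d(\psi,\iota\circ\phi)=h$. Both $\delta_{\iota\circ\phi}$ and $h$ take values in $W$, and hence so does $\delta_\psi$. Step 3 gives $\psi_0:A\to B$ with $\psi_0^\ddag=\phi^\ddag+h\circ\Pi$.

The last assertion follows from (2) and Theorem \ref{main}.
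\end{proof}

\begin{cor}
Let $A$ and $B$ be as in Theorem \ref{main}, with $A$ simple. Then $A$ embeds unitally into $B$ if and only if there are a unit preserving homomorphism $\kappa_0:K_0(A)\to K_0(B)$ and a unital positive linear map $\lambda:\Aff(\T(A))\to\Aff(\T(B))$ with $\lambda\circ\rho_A=\rho_B\circ\kappa_0$. In particular, $\mathcal Z$ embeds unitally into every $B\in\cP$, uniquely up to approximate unitary equivalence.
\end{cor}

\begin{proof}
Necessity is clear. For sufficiency, the UCT gives $\kappa\in KL(A,B)$ which extends $\kappa_0$. All traces on $A$ are faithful, so $(\kappa,\lambda)$ is admissible. For $A=\mathcal Z$ there is exactly one admissible pair, and $K_1(\mathcal Z)=0$.
\end{proof}

\begin{rem}
Let $(\kappa,\lambda)$ be admissible. Let $\Gamma:U_\infty(A)/CU_\infty(A)\to U_\infty(B)/CU_\infty(B)$ be a homomorphism which is compatible with $\kappa$ and $\lambda$ in the sequences of \ref{det}. If $\phi$ is as in Theorem \ref{range}(1), then $\Gamma-\phi^\ddag=h\circ\Pi$ for a homomorphism $h:K_1(A)\to W$. So $(\kappa,\lambda,\Gamma)$ is realized exactly when $h$ vanishes on torsion. This always holds if $K_1(A)$ is torsion free; the free case, for their class of algebras, was obtained by Lin and Niu \cite{LN}.

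In general, it holds if $\Gamma$ and $\kappa$ intertwine the natural maps $K_0(\cdot,\Z/n\Z)\to U_\infty(\cdot)/CU_\infty(\cdot)$ of \cite{CGSTW,GLN}. Indeed, $\phi^\ddag$ and $\kappa$ intertwine them too, and their compositions with $\Pi$ are the Bockstein maps, whose images exhaust $\Tor(K_1(A))$. Thus the existence statement of \cite[Theorem B]{CGSTW} also holds for every $B\in\cP$, with the embeddings taken to be full.
\end{rem}

\end{document}
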